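\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\ph}{{\varphi}}
\newcommand{\ga}{{\gamma}}
\newcommand{\bd}{{\partial}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\gp}[1]{\langle #1\rangle}
\newcommand{\st}[1]{\par\medskip\noindent{\bf #1}}
\newcommand{\pf}[1]{\par\smallskip\noindent\emph{#1}}

\title[Unique factorisation of 2-knots]
{All sums of fibred, spun and one-fusion ribbon 2-knots\\ factor uniquely into primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A 2-knot is developable if compact subsets of the cover of its complement associated to a meridian embed into $S^1\times S^3$, preserving winding numbers. We prove Schubert's theorem for these knots: their prime factorisation is unique up to topological isotopy, and in the smooth category up to invertible knots. Fibred knots, spun knots and their sums are developable in both categories. One-fusion ribbon knots are developable topologically. The knot groups may contain free subgroups of rank 2, since the proof needs topological surgery only for the trivial and infinite cyclic groups.
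\end{abstract}

\maketitle

%===================================================
\section{Introduction}

\subsection{Brief summary}

Kearton and Kurlin \cite{KK} encoded 2-links in 4-space by the central elements of a finitely presented semigroup. We study the arithmetic of another commutative semigroup of knotted surfaces, formed by 2-knots under connected sum.

Schubert \cite{Sch} proved that a classical knot is a sum of primes in a unique way. Kearton \cite{Kea} showed that uniqueness fails for 3-knots, and Bayer \cite{Bay} found counterexamples in further dimensions. Hillman \cite[section~14.3]{Hil} records that essentially nothing is known about uniqueness for 2-knots.

We prove uniqueness up to isotopy for a class containing the classical constructions of Artin and Zeeman, all fibred 2-knots, all one-fusion ribbon 2-knots and all sums of these. The competing factorisation may consist of arbitrary locally flat knots. We do not settle the question for all 2-knots.

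\subsection{Prime 2-knots and developable 2-knots}

We work either in the smooth category or in the topological category, where submanifolds are locally flat. A statement applies to both unless one is named.

\st{Definition 1.1.}
A \emph{2-knot} is an oriented 2-sphere in the oriented 4-sphere, considered up to ambient isotopy. The trivial knot is denoted by $O$. A knot $E$ is \emph{invertible} if $E\#E'=O$ for some $E'$. Knots $K,L$ are \emph{associated} if $K=L\#E$ for an invertible $E$. A non-invertible knot $P$ is \emph{prime} if, whenever $P=K\#L$, one of $K,L$ is invertible.
\medskip

An invertible knot has group $\Z$. So in the topological category it is trivial by Freedman's Theorem~A.2, and associated knots are isotopic. No non-trivial invertible smooth 2-knot is known.

\st{Definition 1.2.}
For a 2-knot $K$, put $X=S^4-K$ and $G=\pi_1X$. Let $\mu\in G$ be a meridian and let $\ph\in H^1(X;\Z)$ be the class with $\ph(\mu)=1$. Denote by $X_H$ the cover associated to a subgroup $H\subset G$. The knot $K$ is \emph{developable} if each compact subset of $X_{\gp{\mu}}$ has an open neighbourhood with an embedding into $S^1\times S^3$ that pulls a generator of $H^1(S^1\times S^3;\Z)$ back to $\ph$.

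\subsection{Main results}

\st{Theorem 1.3.}
Any non-invertible developable 2-knot $K$ is a finite sum of primes. If
$$K=P_1\#\dots\#P_m=Q_1\#\dots\#Q_n$$
for any prime knots $P_i,Q_j$, then $m=n$ and, after reordering, $P_i$ is associated to $Q_i$. In the topological category $P_i$ is isotopic to $Q_i$.
\medskip

Standard surgery arguments do not reach Theorem~1.3. The group of a sum of two topologically non-trivial knots contains a free group of rank~2. The disc embedding theorem is known for amenable groups \cite{Kru}, and its failure for groups containing a free group of rank~2 has been announced in \cite{OAI}.

The key idea of Theorem~1.3 is to pass to the cover associated to the group of one summand. This cover is the exterior of the summand together with a non-compact part whose group is $\Z$. Developability lets us put any compact piece of that part into a standard $S^1\times D^3$, see Lemma~4.1. Hence a second decomposition can be drawn inside a factor of the first. Boden and Nagel \cite{BN} used a similar device for concordance, lifting to the universal cover of a 3-manifold and embedding it into $S^3$.

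Recall that a ribbon 2-knot of $n$ fusions is obtained by joining $n+1$ unlinked spheres by $n$ tubes. Its \emph{ribbon complex} is the 2-complex of the associated presentation of $G$, with a generator for each sphere and a relation $x_i=wx_jw^{-1}$ for each tube. A 2-complex $Y$ has \emph{non-positive immersions} if any finite connected complex with a combinatorial immersion into $Y$ is simply connected or has $\chi\le 0$.

\st{Theorem 1.4.}
(i) A sum $K\#L$ is developable if and only if both $K$ and $L$ are.

\noindent
(ii) All fibred 2-knots and all spun 2-knots are developable.

\noindent
(iii) A ribbon 2-knot whose ribbon complex has non-positive immersions is topologically developable. This applies to all ribbon 2-knots of one fusion.
\medskip

Part (ii) includes the Cappell--Shaneson knots and, by Zeeman's theorem \cite{Zee}, all twist spun knots.

\st{Corollary 1.5.}
In the topological category, the developable 2-knots form a free commutative monoid. Let $K,L$ be sums of fibred, spun and one-fusion ribbon 2-knots.

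\noindent
(i) If $K\#L=K\#L'$ for a locally flat 2-knot $L'$, then $L=L'$.

\noindent
(ii) Let $K=P_1\#\dots\#P_m$, where each $P_i$ is fibred with an irreducible closed fibre other than $S^3$. Then every summand of $K$ is isotopic to the sum of some of the $P_i$.
\medskip

\noindent
\emph{Outline.}
In section~2 we represent 2-knots by spin 4-manifolds and cut these along copies of $S^1\times S^2$. Theorem~1.4 is proved in section~3. Theorem~1.3 and Corollary~1.5 are proved in section~4. The Appendix states the main quoted results.

%===================================================
\section{Representing 2-knots by spin 4-manifolds with necks}

\subsection{Models of 2-knots}

To avoid the smooth Schoenflies problem, we allow knots in oriented homotopy 4-spheres, up to orientation preserving isomorphism of pairs. Definitions~1.1 and 1.2 extend to this larger monoid. Topologically nothing changes. Isomorphic knots in $S^4$ are isotopic, because an orientation preserving automorphism of $S^4$ is isotopic to one supported in a small ball away from the knot. We return to the standard smooth sphere in subsection~4.3.

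\st{Definition 2.1.}
A \emph{model} is a closed oriented spin 4-manifold $M$ with the homology of $S^1\times S^3$, together with the conjugacy class of an element $\mu$ normally generating $\pi_1M$.

Let $X(K)$ be the compact exterior of a knot $K$. The model of $K$ is $M(K)=X(K)\cup(S^1\times D^3)$. Here $\mu$ is the meridian, and the spin structure is the unique extension of the one induced on $X(K)$ by the ambient sphere. If $\ga$ is the core of $S^1\times D^3$, we identify the open complement $X$ with $M(K)-\ga$.

\st{Claim 2.2.}
The map $K\mapsto M(K)$ is a bijection from knots to isomorphism classes of models.

\pf{Proof.}
An oriented circle $\ga\subset M$ representing $\mu$ is unique up to isotopy. The spin structure on $M-\ga$ extends over the surgery on $\ga$ for exactly one of the two framings. This surgery gives a simply connected manifold with $\chi=2$. The belt sphere, oriented so that $\mu$ is its positive meridian, is the required knot. The two constructions are mutually inverse.
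\qed
\medskip

Thus the spin structure distinguishes a knot from its Gluck twist. Both spin structures on $S^1\times S^3$ give $O$, since a twist along the $S^3$ factor exchanges them.

\st{Definition 2.3.}
Take oriented circles in two spin 4-manifolds and remove their tubular neighbourhoods. Identify the boundaries by an orientation reversing map of $S^2$-bundles over $S^1$ that matches the spin structures. This map is unique up to isotopy. The resulting spin manifold is the \emph{circle sum}. It depends only on the homotopy classes of the two circles.

For $k\ge1$, the \emph{$k$-cable} $C^{(k)}$ of a knot $C$ has the following model. Take the circle sum of $M(O)=S^1\times S^3$ along the $k$th power of its meridian and $M(C)$ along its meridian. Keep the meridian of $O$ as the distinguished class.
\medskip

These are cases of the satellite construction \cite{Kan}, \cite[section~14.3]{Hil}. We have $C^{(1)}=C$, and $M(K\#L)$ is the circle sum of $M(K)$ and $M(L)$ along meridians.

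So if $K=Q_1\#\dots\#Q_n$, then $X$ contains disjoint copies of the exteriors $X(Q_j)$. The remaining \emph{central} piece is the complement of $n+1$ parallel circles in $S^1\times S^3$ and has group $\gp{\mu}$. The group $G$ is the amalgamated product of the groups $\pi_1X(Q_j)$ over $\gp{\mu}$. It retracts onto each factor by abelianising the others.

\subsection{Any neck along a power of the meridian splits off a cable}

\st{Definition 2.4.}
A \emph{neck} of \emph{degree} $k\ge1$ in a model $M$ is a submanifold $N\cong S^1\times S^2$ whose \emph{core} $c=S^1\times\{\mathrm{pt}\}$ is conjugate to $\mu^k$.
\medskip

A neck is $\pi_1$-injective. It also separates $M$. Indeed, a non-separating two-sided hypersurface is dual to $\pm\ph$, so $\ph$ vanishes on it.

\st{Lemma 2.5.}
Let a neck of degree $k$ divide $M(K)$ into $W_0$ and $W_1$, and let $\mu$ be represented by a loop in $W_0$. Cap off each $W_i$ by $S^1\times D^3$ to get $M_i$, with the induced spin structure. Then $(M_0,\mu)$ and $(M_1,c)$ are models of knots $K_0$ and $C$. The core $c$ is conjugate to $\mu^k$ in $\pi_1W_0$, and $K=K_0\#C^{(k)}$.

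\pf{Proof.}
Put $G_i=\pi_1W_i=\pi_1M_i$, so that $G=G_0*_{\gp{c}}G_1$. Killing $G_0$ kills $\mu$ and hence $G$. Therefore $c$ normally generates $G_1$, and $H_1(M_1)=\gp{c}\cong\Z$.

Abelianising $G_1$ gives a retraction $G\to G_0$. It shows that $\mu$ normally generates $G_0$, that $H_1(M_0)\cong\Z$, and that $c$ is conjugate to $\mu^k$ in $G_0$. By duality, $H_2(M_i)$ is free of rank $\chi(M_i)$. Since $\chi(M_0)+\chi(M_1)=0$, both $M_i$ are models.

The manifold $M(K)$ is the circle sum of $M_0$ and $M_1$ along $c$. In $M_0$, isotope $c$ to a circle winding $k$ times in a tubular neighbourhood of a meridian. The circle sum replaces this neighbourhood by $X(C^{(k)})$, so $K=K_0\#C^{(k)}$.
\qed
\medskip

Apply Lemma~2.5 to the neck $\bd X(C)\subset X(J\#C)\subset M((J\#C)^{(k)})$. We get
$$(J\#C)^{(k)}=J^{(k)}\#C^{(k)}.\leqno(1)$$
The group of $C^{(k)}$ is $\gp{\mu}*_{\mu^k=c}\pi_1X(C)$. It is cyclic if and only if the group of $C$ is.

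%===================================================
\section{Developable 2-knots}

\subsection{Developability passes to summands and sums}

\st{Claim 3.1.}
Let $K$ be developable. Compact subsets of $X_{\gp{\mu^k}}$ have neighbourhoods embedding into $S^1\times S^3$ so that a generator of $H^1$ pulls back to $\ph/k$. Compact subsets of the universal cover have neighbourhoods embedding into $S^4$.

\pf{Proof.}
Project the compact set to $X_{\gp{\mu}}$ and embed a neighbourhood of the image. By the condition on $\ph$, this embedding lifts to the $k$-fold and infinite cyclic covers. The corresponding covers of $S^1\times S^3$ are $S^1\times S^3$ and $\R\times S^3\subset S^4$.
\qed

\pf{Proof of Theorem~1.4(i).}
The exterior $X(K)$ lies $\pi_1$-injectively in the complement of $K\#L$. So its cover associated to $\gp{\mu}$ lies in the corresponding cover for $K\#L$. Hence a summand of a developable knot is developable.

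Conversely, let $K,L$ be developable. The exterior of $K\#L$ is the union of $X(K)$ and $X(L)$ along a solid torus $S^1\times D^2$ in their boundaries, whose core is $\mu$. The cover associated to $\gp{\mu}$ consists of \emph{pieces} covering $X(K)$ or $X(L)$, glued along \emph{walls} $S^1\times D^2$ or $\R\times D^2$. The dual graph is the quotient of the Bass--Serre tree by $\gp{\mu}$. It is a tree, because $\mu$ fixes the base edge. Take an end of that edge as the root.

A power of $\mu$ fixing a vertex also fixes the path from that vertex to the base edge. Therefore each piece other than the root has the same fundamental group as its wall towards the root. So every piece is associated to a subgroup of a meridian subgroup, and Claim~3.1 applies to it.

Any compact set lies in a union of compact connected submanifolds, one in each piece of a finite subtree containing the root. We choose them so that adjacent ones meet along a whole wall $S^1\times D^2$ or along a ball $[-r,r]\times D^2$. Let $R$ be one of them at a leaf, attached along $F$ to its predecessor $R'$. Embed $R$ into $S^1\times S^3$ if $F$ is a solid torus, and into $S^4$ if $F$ is a ball.

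An outer collar $F\times[-1,0]$ of $F$ is a tubular neighbourhood of a generating circle or of a point. The ambient manifold is the double of this neighbourhood. Hence $R$ embeds into $F\times[0,1]$ by a map identifying $F$ with $F\times\{0\}$. Thus $R'\cup R$ embeds into $R'\cup_F(F\times[0,1])\cong R'$, preserving $\ph$ and fixing the other walls. Removing the leaves one at a time, we embed the whole union into a compact part of the root piece, and then into $S^1\times S^3$.
\qed

\st{Lemma 3.2.}
A developable knot $E$ with group $\Z$ is invertible.

\pf{Proof.}
Here $X_{\gp{\mu}}=X$, so $X(E)$ embeds into $S^1\times S^3$ and its boundary becomes a neck of degree~1. Choose the orientation and spin structure on $S^1\times S^3$ that restrict to those of $X(E)$. Lemma~2.5 gives $O=K_0\#E$.
\qed

\subsection{Any fibred or spun 2-knot is developable}

The inclusion $X\subset M=M(K)$ is an isomorphism on $\pi_1$. So $X_{\gp{\mu}}$ is an open subset of the cover $M_{\gp{\mu}}$, and it suffices to embed neighbourhoods of compact subsets of $M_{\gp{\mu}}$.

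\pf{Proof of Theorem~1.4(ii).}
If $K$ is fibred, then $M$ is the mapping torus of an orientation preserving automorphism of a closed 3-manifold $F$. We may take it to be a diffeomorphism. Since $\ph(\mu)=1$, the cover $M_{\gp{\mu}}$ is the mapping torus of a lift $f$ to the universal cover $\widetilde F$.

The preimage in $\widetilde F\times[0,1]$ of a given compact set lies in $(\Int R)\times[0,1]$ for some punctured 3-sphere $R$, by Theorem~A.4(i). Choose a larger punctured sphere containing $R\cup f(R)$, and an embedding $\iota$ of it into $S^3$.

The embeddings $\iota$ and $\iota f$ of $R$ induce the same orientation, and their complementary regions are balls. So there is an orientation preserving diffeomorphism $g$ of $S^3$ with $g\iota=\iota f$ on $R$. The map $(x,s)\mapsto(\iota(x),s)$ embeds a neighbourhood of our compact set into the mapping torus of $g$, respecting the projections to $S^1$. This mapping torus is $S^1\times S^3$ by Theorem~A.4(ii).

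Now let $K$ be spun from a classical knot with exterior $V$. Then
$$M=(V\times S^1)\cup(\bd V\times D^2)=\bd(V\times D^2),\qquad \pi_1M=\pi_1V.$$
Hence $M_{\gp{\mu}}=\bd(V_{\gp{\mu}}\times D^2)$. By Theorem~A.4(iii), the cover $V_{\gp{\mu}}$ is a solid torus with a closed subset of its boundary removed. Therefore the whole of $M_{\gp{\mu}}$ is an open subset of $\bd(S^1\times D^2\times D^2)=S^1\times S^3$, and $\mu$ goes to a generator.
\qed

\subsection{Any one-fusion ribbon 2-knot is topologically developable}

We use Stallings folds \cite{Sta} on 2-complexes, as is usual in the theory of non-positive immersions.

\pf{Proof of Theorem~1.4(iii).}
The manifold $M(K)$ bounds the exterior $Z$ of a ribbon 3-disc in $D^5$. This is a handlebody with one handle for each cell of the ribbon complex $Y$. For any 5-dimensional handlebody with handles of index at most 2, the inclusion of the boundary is an isomorphism on $\pi_1$. So $M_{\gp{\mu}}=\bd\widehat Z$, where $\widehat Z$ and $\widehat Y$ are the covers associated to $\gp{\mu}$.

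Given a compact subset of $\bd\widehat Z$, choose a finite connected subhandlebody $Z_0$ that carries $\mu$ and contains all handles meeting this subset. Let $Y_0\subset\widehat Y$ be the corresponding subcomplex. The group $\pi_1Y_0$ is generated by $\mu$ and finitely many edge loops that are contractible in $\widehat Y$. Attach van Kampen diagrams along these loops. We get a finite complex $Y'\supset Y_0$ and a combinatorial map $Y'\to\widehat Y$ that is an isomorphism on $\pi_1\cong\Z$.

Fold the 1-skeleton of $Y'$ until it is immersed. Then identify 2-cells with the same attaching map and the same image. This factors the map as $Y'\to Y_1\to\widehat Y$, where the first map is $\pi_1$-surjective and the second is an immersion. Hence $\pi_1Y_1\cong\Z$, and $\chi(Y_1)\le0$ by hypothesis. The complex $Y_0$ embeds into $Y_1$, because it embeds into $\widehat Y$.

Build a handlebody $Z_1\supset Z_0$ by taking, for each cell of $Y_1$, a copy of the corresponding handle of $\widehat Z$. The attaching regions do not overlap, since $Y_1$ is immersed. For the same reason, the new handles meet $Z_0$ only where handles of $\widehat Z$ outside $Z_0$ do. So a neighbourhood of our compact set lies in $\bd Z_1$.

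The closed orientable manifold $\bd Z_1$ has group $\gp{\mu}$, and
$$b_2(\bd Z_1)=\chi(\bd Z_1)=2\chi(Y_1)\le0.$$
By Theorem~A.2 it is homeomorphic to $S^1\times S^3$. The class $\ph$ pulls back from $\widehat Z$ to a generator of $H^1(\bd Z_1)$, as required.

For one fusion, $Y$ has two generators and one relator. We may cyclically reduce the relator by an isotopy of the attaching circle. It is not a proper power since $H_1(Y)\cong\Z$, so Theorem~A.5 applies.
\qed

%===================================================
\section{Unique factorisation of developable 2-knots}

In this section $K$ is a developable knot with complement $X=M(K)-\ga$ and group~$G$.

\subsection{Compact subsets of a cover fit into the model of a companion}

A \emph{companion} in $X$ is a compact 4-dimensional submanifold $W\subset X$ bounded by a neck. The meridian is represented outside $W$. So by Lemma~2.5, $W$ with its induced spin structure is the exterior of a well-defined knot $C$. Its group $H=\pi_1W$ is a subgroup of $G$.

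\st{Lemma 4.1.}
Let $W=X(C)$ be a companion with group $H$. Any compact subset of $X_H$ lies in a compact connected 4-dimensional submanifold $R$ with an embedding into $M(C)$ such that

\noindent
(i) the embedding preserves the orientation and the spin structure;

\noindent
(ii) it induces the same homomorphism $\pi_1R\to H$ as the inclusion $R\subset X_H$.

\pf{Proof.}
Let $N=\bd W$ have core $c$ and degree $k$. The companion lifts to $X_H$, so $X_H=W\cup_NU$. Since $H=H*_{\gp{c}}\pi_1U$, we have $\pi_1U=\gp{c}$. Hence $U$ lifts to $X_{\gp{c}}\cong X_{\gp{\mu^k}}$, and Claim~3.1 applies to its compact subsets.

\pf{Step 1.}
Choose a compact connected submanifold $R_0\subset U$ containing a collar of $N$, such that $R=W\cup R_0$ contains the given set. The group $\pi_1R_0$ is finitely generated. So there is a larger such submanifold $R_1\subset U$ in which every loop of $R_0$ is homotopic to a power of $c$.

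We also need a circle $\delta\subset U-R_1$ homotopic to $c$ in $U$. Consider the component of the preimage of $X-\Int W$ that is adjacent to $N$. It is the cover of $X-\Int W$ associated to $\gp{c}$. By Lemma~2.5, the element $c$ is conjugate to $\mu^k$ in $\pi_1(X-\Int W)$. So this component contains a $k$-fold cover of a punctured neighbourhood of $\ga$. Choose $\delta$ there, lying over points so close to $\ga$ that $\delta$ misses $R_1$.

\pf{Step 2.}
Take a compact connected submanifold of $U$ containing $R_1\cup\delta$, and embed a neighbourhood of it into $S^1\times S^3$ by Claim~3.1. Then $N$ becomes a neck of degree~1. By Lemma~2.5 its sides are exteriors $X(J)$ and $X(J')$ with $J\#J'=O$. Say $R_1\cup\delta\subset X(J)$.

The group of $J$ is $\Z$, so $\delta$ is a meridian of $J$. Form the circle sum with $M(J')$ along $\delta$, away from $R_1$. This turns $X(J)$ into $X(J\#J')=S^1\times D^3$. So $R_1$ embeds into $S^1\times D^3$ with $N$ as the boundary. By Theorem~A.1 we obtain an embedding $W\cup R_1\to M(C)$ that is the identity on $W$.

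\pf{Step 3.}
The embedding preserves orientation, because $W\cup R_1$ is connected. Every loop of $R$ is homotopic in $W\cup R_1$ to a loop of $W$, which proves (ii). The two spin structures on $W\cup R_1$ differ by a class in $H^1(W\cup R_1;\Z/2)$ vanishing on $W$. For the same reason this class vanishes on $R$, which proves (i).
\qed

\subsection{Any prime summand is matched with one factor of another decomposition}

The groups of corresponding prime factors need not be conjugate in $G$. For instance, the companion of a $k$-cable can be conjugated by an element commuting with $\mu^k$ but not with $\mu$. So we match companions rather than the factors themselves.

Let $P$ be a prime summand of $K$ with group $A\subset G$. Let $K=Q_1\#\dots\#Q_n$ be any decomposition, with groups $B_j\subset G$. We choose $A$ and all $B_j$ to contain $\mu$. The trivial group counts as cyclic below.

\st{Proposition 4.2.}
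There is exactly one pair, consisting of an index $j$ and a double coset $AgB_j$, for which $H=A\cap gB_jg^{-1}$ is not cyclic. Moreover, $X$ contains a companion $X(C)$ whose group is conjugate to $H$, such that $P$ is associated to $C^{(k)}$. Here $\ph(H)=k\Z$ and $k\ge1$.

\pf{Proof.}
By Theorem~1.4(i) and Lemma~3.2, the group $A$ is not cyclic. Let $T$ be the Bass--Serre tree \cite{Ser} of the decomposition of $X$ along the necks $\bd X(Q_j)$. Its edges and central vertices have stabilisers conjugate to $\gp{\mu}$. The other vertices have stabilisers conjugate to the $B_j$.

The preimages of the necks cut $X_A$ into pieces with dual graph $\Gamma=A\backslash T$. The free group $\pi_1\Gamma$ is a quotient of $A$ in which $\mu$ dies, so $\Gamma$ is a tree. Its root will be the image of the central base vertex, with group $\gp{\mu}$. Each edge $e$ of $\Gamma$ gives a splitting
$$A=A_e^-*_{A_e}A_e^+,$$
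where $A_e$ is cyclic and $A_e^-$ is the group of the side containing the root.

Killing $A_e^-$ kills $A$, so $A_e$ normally generates $A_e^+$. Call $e$ \emph{essential} if $A_e^+\neq A_e$. In that case $A_e$ is infinite cyclic and $A_e^+$ is not cyclic.

\pf{Step 1.}
We realise the splitting of an essential edge $e$ inside $M(P)$. The corresponding hypersurface $N_e\subset X_A$ is a finite cover of $S^1\times S^2$. Its core is $c=g\mu^kg^{-1}\in A$ for some $g\in G$ and $k\geq 1$. Applying the retraction $G\to A$, we see that $c$ is conjugate to $\mu^k$ in $A$.

The groups $A_e^{\pm}$ are finitely generated, since $A$ and $A_e$ are. On each side of $N_e$ take a compact connected submanifold that contains a collar of $N_e$ and carries the group of that side. Embed their union into $M(P)$ by Lemma~4.1, applied to the companion $X(P)$.

Then $N_e$ becomes a neck in $M(P)$. The groups $G_0,G_1$ of its sides contain $A_e^-$ and $A_e^+$, respectively. Since $A_e^-$ and $A_e^+$ generate $A=G_0*_{\gp{c}}G_1$, the normal form theorem gives $G_0=A_e^-$ and $G_1=A_e^+$. By Lemma~2.5,
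$$P=E_e\#C_e^{(k)},$$
where $E_e$ has group $A_e^-$ and $C_e$ has group $A_e^+$. The cable has a non-cyclic group, so it is not invertible. As $P$ is prime, $E_e$ is invertible. In particular, $A_e^-$ is cyclic.

The side $X(C_e)\subset M(P)$ misses a circle representing $\mu$. An ambient isotopy therefore moves it into $X(P)\subset X$. There it is a companion whose group is conjugate to $A_e^+$. Since $c$ normally generates this group, $\ph(A_e^+)=k\Z$.

\pf{Step 2.}
We show that the essential edges form a finite non-empty path starting at the root. An edge between the root and an essential edge is essential, because its far side has a non-cyclic group. Of two essential edges $e,f$, one lies beyond the other. Otherwise the cyclic group $A_e^-$ would contain $A_f^+$.

The finitely generated group $A$ is carried by a finite subtree containing the root, and no edge outside that subtree is essential. Finally, if there were no essential edges, $A$ would equal the root group $\gp{\mu}$.

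\pf{Step 3.}
Let $e$ be the last essential edge and $v$ its far endpoint. Each further edge $f$ at $v$ has $A_f^+=A_f$. So $A_e^+$ is the group $H$ of the vertex $v$. Any other vertex lies on the root side of $e$ or beyond an inessential edge, so its group is cyclic.

The non-central vertices of $\Gamma$ correspond to the double cosets $AgB_j$, and their groups are conjugate to $A\cap gB_jg^{-1}$. This proves the first statement. The second follows from Step~1 with $C=C_e$.
\qed

\st{Proposition 4.3.}
Let $W=X(C)$ and $W'=X(C')$ be companions in $X$ with conjugate groups. Then $C=J\#C'$ for a knot $J$ with group $\Z$.

\pf{Proof.}
Choose base paths so that both groups equal $H$. Let $c,c'\in H$ be the cores of the boundaries. Each normally generates $H$, so both necks have the same degree $k$. Thus $c$ and $c'$ are conjugate in $G$.

We check that they are conjugate in $H$. Consider the Bass--Serre tree of the splitting of $G$ along $\bd W$. The element $c'$ fixes the vertex with stabiliser $H$. It also fixes some edge, being conjugate to $c$. Hence it fixes an edge at that vertex. So $c'=hc^lh^{-1}$ for some $h\in H$, and applying $\ph$ gives $l=1$.

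Lift $W'$ to $X_H$ and embed it into $M(C)$ by Lemma~4.1. The embedding preserves the orientation and spin structure, and is an isomorphism on $\pi_1$. The boundary $\bd W'$ becomes a neck of degree~1. Lemma~2.5 gives $C=J\#C'$. The group of $J$ is $\Z$, because $W'$ carries the whole of $H$.
\qed

\subsection{Any two prime factorisations agree}

\pf{Proof of Theorem~1.3.}
By Theorem~1.4(i) and Lemma~3.2, every non-invertible summand of $K$ has a non-cyclic group. A decomposition into $r$ such summands presents $G$ as a chain of $r$ groups amalgamated over the proper subgroup $\gp{\mu}$. Theorem~A.3 bounds $r$. A decomposition with the maximal $r$ consists of primes.

Now take two prime factorisations, with groups $A_i$ for $P_i$ and $B_j$ for $Q_j$. Say that $i$ and $j$ are \emph{matched} if some intersection $H=A_i\cap gB_jg^{-1}$ is not cyclic. By Proposition~4.2, each $i$ is matched with exactly one $j$. Exchanging the factorisations, each $j$ is matched with exactly one $i$. Hence $m=n$.

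Fix a matched pair. The non-cyclic intersection seen from $Q_j$ is $B_j\cap g^{-1}A_ig=g^{-1}Hg$. So Proposition~4.2 gives companions $X(C)$ and $X(C')$ with conjugate groups, such that $P_i$ is associated to $C^{(k)}$ and $Q_j$ is associated to $C'^{(k)}$. The number $k$ is the same for both, since $\ph(H)=k\Z$.

By Proposition~4.3 and formula (1),
$$C^{(k)}=J^{(k)}\#C'^{(k)},$$
where $J^{(k)}$ has group $\Z$. The knot $J^{(k)}$ is a summand of $K$, so it is developable, and invertible by Lemma~3.2. Therefore $P_i$ and $Q_j$ are associated.

It remains to return to smooth knots in the standard sphere. If $P=Q\#E$ and $P,Q$ lie in $S^4$, then the ambient sphere of $E$ is also $S^4$. So invertibility and association of knots in $S^4$ mean the same in both monoids. In particular, the existence argument applies within $S^4$.

A knot $P$ that is prime among knots in $S^4$ is also prime in the larger monoid. Indeed, let $P=P'\#P''$, with ambient spheres $\Sigma',\Sigma''$. Let $O',O''$ be trivial knots in small balls in $\Sigma',\Sigma''$. Then $O'\#O''=O$, and $P=(P'\#O'')\#(P''\#O')$ is a decomposition into knots in $S^4$. One of these is invertible, hence so is $P'$ or $P''$. So the uniqueness statement applies within $S^4$ too.
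\qed

\pf{Proof of Corollary~1.5.}
The first statement follows from Theorems~1.3 and 1.4(i).

(i) The knot $L'$ is a summand of the developable knot $K\#L$, so it is developable. Now cancel $K$ in the free commutative monoid.

(ii) The commutator subgroup for a sum of two knots is the free product of their commutator subgroups. For $P_i$ it is the fundamental group of an irreducible closed 3-manifold other than $S^3$. Such a group is non-trivial and is not a proper free product \cite{AFW}. Hence $P_i$ is prime by Theorem~A.2. Given $K=L'\#L''$, factor $L'$ and $L''$ into primes and apply Theorem~1.3.
\qed

%===================================================
\section*{Appendix: the quoted results}

We use freely that homotopic circles in a 4-manifold are ambient isotopic and have tubular neighbourhoods. We also use that compact sets lie in compact 4-dimensional submanifolds. For the topological versions see \cite[chapters~8, 9]{FQ}.

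\st{Theorem A.1.} \cite{Glu}
Any diffeomorphism or homeomorphism of $S^1\times S^2$ extends to one of $S^1\times D^3$.

\st{Theorem A.2.} \cite[sections~10.1, 10.7, 11.7]{FQ}
A homotopy 4-sphere is homeomorphic to $S^4$. A closed orientable 4-manifold with $\pi_1\cong\Z$ and $b_2=0$ is homeomorphic to $S^1\times S^3$. A locally flat 2-knot with group $\Z$ is topologically trivial.

\st{Theorem A.3.} \cite{BF}
Let $G$ be finitely presented. There is a bound on the number of vertices in a decomposition of $G$ as a finite tree of groups, where every edge group is infinite cyclic and proper in both adjacent vertex groups.
\medskip

The use of accessibility to bound the length of a sum of knots is due to Dunwoody and Fenn \cite{DF}.

\st{Theorem A.4.}
(i) Any compact subset of the universal cover of a closed orientable 3-manifold lies in a punctured 3-sphere, that is, $S^3$ minus the interiors of finitely many disjoint balls. Indeed, by geometrisation this cover is a tree-like connected sum of copies of $S^3$ and $\R^3$, see \cite{AFW}.

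\noindent
(ii) \cite{Cer} Any orientation preserving diffeomorphism of $S^3$ is isotopic to the identity.

\noindent
(iii) \cite{Sim} The cover of a classical knot exterior associated to a meridian subgroup is a solid torus with a closed subset of its boundary removed.

\st{Theorem A.5.} \cite{HW,LW}
The 2-complex of a one-relator presentation has non-positive immersions if the relator is non-empty, cyclically reduced and not a proper power.

%===================================================
\end{document}
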